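\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introforms}{Theorem \ref{thm:forms}}
\newtheorem*{introquot}{Theorem \ref{thm:quotient}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Finite quotients and small triangulations of spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

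\begin{document}

\begin{abstract}
We prove that a $d$-dimensional spherical space form with a fixed nontrivial
fundamental group has a triangulation with $\exp(O(\sqrt d))$ vertices, and
that this order of growth is optimal. The construction comes from a general
result on quotients of simplicial complexes by finite groups, which need not act
freely. The same result determines the order of growth for all finite quotients
of Stiefel manifolds of $k$-frames by a fixed group of frame changes, including
real flag manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The vertex number $\nu(M)$ of a compact polyhedron $M$ is the least number of
vertices of a simplicial complex homeomorphic to $M$. It behaves badly under
finite quotients. If a finite group $\Gamma$ acts on a simplicial complex, then
different simplices of the quotient can have the same vertices, and the standard
remedy is to subdivide barycentrically first \cite[Section III.1]{Bredon}. In
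dimension $d$, this creates at least $2^{d+1}-1$ vertices within a single simplex.

The basic test cases are the spherical space forms $S^d/\Gamma$, where
$\Gamma\subseteq O(d+1)$ acts freely. For $\RP^d$, K\"uhnel \cite{Kuhnel} gave a
triangulation with $2^{d+1}-1$ vertices, and Arnoux--Marin \cite{AM} proved a
quadratic lower bound; see \cite{GMP} for further bounds of cohomological origin.
The exponential barrier was broken by Adiprasito, Avvakumov, and Karasev
\cite{AAK}, who showed that
\[\nu(\RP^d)\le e^{(1/2+o(1))\sqrt d\log d}.\]
This leaves the problem of finding the growth of the vertex number for lens spaces
and the other space forms. We know of no earlier subexponential triangulations of
space forms whose fundamental group has order greater than two.

We solve this problem for every fixed fundamental group, up to the constant in the
exponent.

\begin{introforms}
For every nontrivial finite group $\Gamma$, there is a constant $C_\Gamma$ such
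that every spherical space form $S^d/\Gamma$ with $d\ge 1$ satisfies
\[|\Gamma|^{-1}e^{\sqrt d/8}\;\le\;\nu(S^d/\Gamma)\;\le\; e^{C_\Gamma\sqrt d}.\]
The upper bound is achieved by a PL triangulation, and it also holds for
orthogonal actions that are not free. Every $d$-dimensional lens space
$L(p;q_1,\dots,q_k)$ has a PL triangulation with at most $(6p)^{4\sqrt{d+1}}$
vertices.
\end{introforms}

In particular, lens spaces with arbitrary weights have subexponential
triangulations as long as $\log p=o(\sqrt d)$.

The upper bound has little to do with spheres. It follows from a replacement for
barycentric subdivision that applies to every simplicial action of a finite group.

\begin{introquot}[Explicit constants are given in Section~\ref{subsec:quotient}]
If a finite group $\Gamma$ acts on a finite simplicial complex $K$ with $n$ orbits
of vertices, then
\[\nu(|K|/\Gamma)\le \exp\big(O_\Gamma(\sqrt n)\big).\]
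\end{introquot}

The exponent $\sqrt n$ is optimal for every nontrivial $\Gamma$; see
Example~\ref{ex:sharp}. As in \cite{AAK}, the starting point is a subdivision of a
simplex in which adjacent vertices have intersecting supports. We obtain one from
the Minkowski sum of two polytopes built by alternating products and free sums.
These are the nonnegative parts of Hanner polytopes \cite{Hanner} of the kind used
by Figiel--Lindenstrauss--Milman \cite{FLM} to produce symmetric polytopes with
few vertices and few facets. To handle fixed points, we take a product of such
subdivisions, one for each stabilizer, and refine it according to chains of sets
of stabilizers.

Allowing fixed points is useful even if one only cares about manifolds. A Stiefel
manifold is cut out of a sphere by a bounded number of equations, and a group that
acts freely on it usually has fixed points on that sphere. In
Theorem~\ref{thm:stiefel}, we use this to show that, for fixed $k$, the manifold
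of flags $F_1\subset\dots\subset F_k\subset\R^n$ with $\dim F_i=i$ has vertex
number $\exp(\Theta(\sqrt n))$.

\begin{remark}
The contribution of this paper is the upper bounds for general $\Gamma$. We
understand that superpolynomial lower bounds for $\RP^d$ have recently been
obtained by Frick, Hosseini, and their coauthors. We give a complete proof of the
lower bound that we need, but claim no priority for it. We do not determine the
best dependence on $|\Gamma|$, and we do not treat quotients by groups of positive
dimension, such as quaternionic projective space.
\end{remark}

\subsection*{Plan of the paper}

Section~\ref{sec:subdivisions} constructs the subdivisions and proves
Theorem~\ref{thm:quotient}, using only elementary polyhedral geometry.
Section~\ref{sec:lower} proves the lower bound by Morse theory. The two are applied
to space forms in Section~\ref{sec:forms} and to quotients of Stiefel manifolds in
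Section~\ref{sec:stiefel}.

\section{Subdivisions and finite quotients}
\label{sec:subdivisions}

All complexes in this paper are finite, and all logarithms are natural. We write
$[n]=\{1,\dots,n\}$, and for a finite set $I$, we denote by $\Delta^I\subseteq\R^I$
the simplex spanned by the standard basis vectors $e_i$. The {\bf support}
$\supp(x)$ of a point of $\Delta^I$, or of a simplicial complex, is the set of
vertices at which its barycentric coordinate is positive.

We use one standard fact about polytopal complexes (see \cite[Section 4.3]{DRS}).
Suppose that the vertices of each cell are totally ordered, compatibly with
passage to faces. Inductively cone the first vertex of each cell over the
triangulations of the faces not containing it. The result is a triangulation with
no new vertices, called the {\bf pulling triangulation}.

\subsection{A subdivision of the simplex}

Let $\Omega_h$ be the set of binary words of length $h$. For
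$A\subseteq\Omega_h$ and $\epsilon\in\{0,1\}$, let
$\epsilon A\subseteq\Omega_{h+1}$ be the result of placing $\epsilon$ in front of
each word of $A$.

\begin{definition}
Define families $\calX_h$ and $\calY_h$ of subsets of $\Omega_h$ by
$\calX_0=\calY_0=\{\emptyset,\Omega_0\}$ and
\begin{align*}
\calX_{h+1}&:=\{0B_0\cup 1B_1\;|\;B_0,B_1\in\calY_h\},\\
\calY_{h+1}&:=\{\epsilon A\;|\;\epsilon\in\{0,1\},\;A\in\calX_h\}.
\end{align*}
\end{definition}

Both families contain all singletons and are closed under taking subsets. Their
maximal members are the familiar certificates of an alternating AND--OR tree. For
$w\in\R^{\Omega_h}$, the {\bf weight} of a set $A$ is $\sum_{i\in A}w_i$.

\begin{lemma}
\label{lem:meet}
Let $w\in\R_{\ge0}^{\Omega_h}$ be nonzero. If $A$ has maximum weight in $\calX_h$
and $B$ has maximum weight in $\calY_h$, then $A\cap B\neq\emptyset$.
\end{lemma}

\begin{proof}
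This is clear for $h=0$. For $h>0$, write $A=0B_0\cup1B_1$ and $B=\epsilon A'$, and
let $w'$ be the restriction of $w$ to
$\epsilon\Omega_{h-1}\cong\Omega_{h-1}$. Since $\calY_h$ contains all singletons,
$B$ has positive weight, so $w'\ne0$. The sets $A'$ and $B_\epsilon$ have maximum
$w'$-weight in $\calX_{h-1}$ and $\calY_{h-1}$, respectively, and hence they
intersect by induction.
\end{proof}

\begin{proposition}
\label{prop:simplex}
For every $n\ge1$, there is a polytopal subdivision $\calT_n$ of $\Delta^{[n]}$
such that
\begin{enumerate}
\item[(a)] $\calT_n$ has at most $2^{10\sqrt n-3}$ vertices;
\item[(b)] the support of each vertex has at most $4\sqrt n$ elements;
\item[(c)] any two vertices of the same cell have intersecting supports.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m=2^j$ be the least power of two with $m^2\ge n$, so that $m\le2\sqrt n$, and
set $h=2j$. The three properties pass to faces, so it is enough to construct a
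subdivision of $\Delta^{\Omega_h}$ with the stated bounds.

From the definition, we have
\[|\calX_{i+2}|\le4|\calX_i|^2\quad\text{and}\quad|\calY_{i+2}|\le2|\calY_i|^2.\]
Thus $4|\calX_h|\le8^m$ and $2|\calY_h|\le4^m$. The largest size of a member of
either family doubles when $i$ increases by two, so all members of $\calX_h$ and
$\calY_h$ have at most $m$ elements. Consider the Minkowski sum
\[R:=\operatorname{conv}\{\mathbf 1_A\;|\;A\in\calX_h\}
+\operatorname{conv}\{\mathbf 1_B\;|\;B\in\calY_h\},\]
where $\mathbf 1_A$ is the indicator vector of $A$. Its vertices have the form
$\mathbf 1_A+\mathbf 1_B$. There are at most $32^m/8\le2^{10\sqrt n-3}$ of them,
and each has at most $2m\le4\sqrt n$ nonzero coordinates.

The polytope $R$ contains every $e_i$, and if $z\in R$ and $0\le z'\le z$
coordinatewise, then $z'\in R$. Consequently, each facet of $R$ that is not in a
coordinate hyperplane is given by an inequality $\langle w,z\rangle\le b$ with
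$w\ge0$ and $b>0$. Every ray from the origin in the nonnegative orthant meets the
union of these facets exactly once. Their radial projections therefore form a
polytopal subdivision of $\Delta^{\Omega_h}$, which satisfies (a) and (b).

Suppose that $\mathbf 1_A+\mathbf 1_B$ and $\mathbf 1_{A'}+\mathbf 1_{B'}$ lie on
the facet with normal vector $w$. Then $A$ and $B'$ have maximum $w$-weight in
their families. By Lemma~\ref{lem:meet} they intersect, which proves (c).
\end{proof}

\begin{example}
The definition of $R$ also makes sense for $h=1$, where it gives the pentagon with
vertices
\[(0,0),\;(2,0),\;(2,1),\;(1,2),\;(0,2).\]
The corresponding subdivision cuts a segment into three pieces. Its two endpoints
have disjoint supports, and they are no longer adjacent.
\end{example}

\subsection{Products of subdivisions}

Let $\calS$ be a finite set. We write a point of $\Delta^{\calS\times[n]}$ as
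$x=(x_H)_{H\in\calS}$ with $x_H\in\R^n_{\ge0}$, and we denote the sum of the
coordinates of $x_H$ by $m_H$. The {\bf type} of $x$ is
\[\calS(x):=\{H\in\calS\;|\;x_H\ne0\}.\]

\begin{definition}
Take the product of $|\calS|$ copies of the fan over $\calT_n$, and refine it by
all of the hyperplanes $m_H=m_{H'}$. We denote by $\calT_n^{\calS}$ the induced
polytopal subdivision of $\Delta^{\calS\times[n]}$.
\end{definition}

This subdivision is invariant under permutations of $\calS$. For a product of
one-dimensional fans, the analogous refinement is the fan of decorated chains of
Clader--Damiolini--Li--Ramadas \cite[Section 4.1]{CDLR}. The description by chains
persists in our setting.

\begin{lemma}
\label{lem:product}
If $x$ is a vertex of $\calT_n^{\calS}$, then $|\calS(x)|\,x_H$ is a vertex of
$\calT_n$ for each $H\in\calS(x)$. If $x$ and $y$ are vertices of the same cell,
then one of their types contains the other, and
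\[\supp(x_H)\cap\supp(y_H)\ne\emptyset\quad\text{for all }H\in\calS(x)\cap\calS(y).\]
\end{lemma}

\begin{proof}
The cone over a maximal cell is specified by an ordering $H_1,\dots,H_\ell$ of
$\calS$ and cells $\tau_1,\dots,\tau_\ell$ of $\calT_n$. It consists of the points
such that
\[x_{H_i}\in\R_{\ge0}\,\tau_i\quad\text{and}\quad m_{H_1}\ge\dots\ge m_{H_\ell}.\]
Write $x_{H_i}=m_{H_i}t_i$ with $t_i\in\tau_i$, and set $m_{H_{\ell+1}}=0$. Then
\[x=\sum_{j=1}^{\ell}(m_{H_j}-m_{H_{j+1}})\,(t_1,\dots,t_j,0,\dots,0).\]
Each $(t_1,\dots,t_j)$ is a convex combination of vertices of
$\tau_1\times\dots\times\tau_j$. Hence the cone is generated by the vectors
$(t_1,\dots,t_j,0,\dots,0)$ in which each $t_i$ is a vertex of $\tau_i$. All of the
assertions follow from this and Proposition~\ref{prop:simplex}(c).
\end{proof}

\subsection{Quotients of simplicial complexes}
\label{subsec:quotient}

Let a finite group $\Gamma$ act simplicially on $K$. We say that the action is
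{\bf separated} if no edge joins two vertices of the same orbit. In this case, a
closed simplex $\sigma$ contains at most one point of each orbit of $|K|$. Indeed,
if $x$ and $\gamma x$ lie in $\sigma$, then $\gamma$ sends each vertex in
$\supp(x)$ to a vertex of $\sigma$, and so fixes it. In particular, invariant
subdivisions of a separated action are separated.

\begin{theorem}
\label{thm:quotient}
Let a finite group $\Gamma$ act on a simplicial complex $K$ with $n$ orbits of
vertices. Then $K$ has an invariant simplicial subdivision $K'$ with
$\exp(O_\Gamma(\sqrt n))$ vertices whose simplices map injectively onto the
simplices of a triangulation $K'/\Gamma$ of $|K|/\Gamma$.

If the action is separated and exactly $\ell$ subgroups occur as stabilizers of
vertices, then $K'$ can be chosen with at most
\[(6|\Gamma|)^{4\ell\sqrt n}\]
vertices.
\end{theorem}

\begin{proof}
We first reduce to the second statement. Each simplex of $K$ is the join of its
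intersections with the vertex orbits. Replace it by the join of the barycentric
subdivisions of these intersections. The new vertices correspond to subsets of
single orbits, so there are at most $2^{|\Gamma|}n$ of them. Adjacent new vertices
come either from different orbits or from subsets of different sizes, so the new
action is separated. Since $\ell$ is bounded in terms of $\Gamma$, the first
statement follows from the second.

Assume now that the action is separated. Number the vertex orbits by $[n]$, let
$c(v)$ be the number of the orbit of $v$, and let $\calS$ be the set of
stabilizers $\Gamma_v$ of vertices. Define a simplicial map
\[f:|K|\to\Delta^{\calS\times[n]},\qquad v\mapsto e_{(\Gamma_v,\,c(v))}.\]
It is injective on each simplex, and it is equivariant when $\Gamma$ acts on
$\calS$ by conjugation. Pulling back $\calT_n^{\calS}$ to each simplex therefore
gives an invariant polytopal subdivision of $K$. Order the orbits of its vertices.
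No cell contains two vertices of one orbit, so this orders the vertices of every
cell, compatibly with faces and with the action. Let $K'$ be the resulting pulling
triangulation, which is invariant.

For a vertex $x$ of $K'$, the type $\calS(x):=\calS(f(x))$ is the set of
stabilizers of the vertices in $\supp(x)$; supports are taken in $K$ throughout.
By Lemma~\ref{lem:product}, $x$ is determined by specifying, for each $H$ in its
type, a vertex $t$ of $\calT_n$ and one vertex of $K$ in each orbit belonging to
$\supp(t)$. By Proposition~\ref{prop:simplex}, the number of vertices of $K'$ is
thus at most
\[\left(1+2^{10\sqrt n-3}|\Gamma|^{4\sqrt n}\right)^{\ell}
\le(6|\Gamma|)^{4\ell\sqrt n}.\]

It remains to show that two simplices of $K'$ with the same vertex orbits are
translates of one another. Let these simplices be $\{x_0,\dots,x_r\}$ and
$\{\gamma_0x_0,\dots,\gamma_rx_r\}$. By Lemma~\ref{lem:product}, the types of the
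$x_i$ form a chain, so we may number them so that
$\calS(x_i)\subseteq\calS(x_0)$ for all $i$. After translating the second simplex,
we may also assume that $\gamma_0=1$.

Fix $i$ and $H\in\calS(x_i)$. The points $x_0$ and $x_i$ lie in one simplex of $K$,
on which $f$ is injective. Lemma~\ref{lem:product} therefore gives a vertex
\[v\in\supp(x_0)\cap\supp(x_i)\quad\text{with}\quad\Gamma_v=H.\]
The points $x_0$ and $\gamma_ix_i$ also lie in one simplex of $K$, and that simplex
contains both $v$ and $\gamma_iv$. Since the action is separated,
$\gamma_iv=v$, so $\gamma_i\in H$. This holds for every $H\in\calS(x_i)$, and hence
$\gamma_i$ fixes every vertex in $\supp(x_i)$. Thus $\gamma_ix_i=x_i$, and the two
simplices coincide.

Let $K'/\Gamma$ be the simplicial complex whose faces are the sets of vertex orbits
of simplices of $K'$. The simplicial map $K'\to K'/\Gamma$ is injective on each
simplex, and we have just shown that its fibers are exactly the orbits. It
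therefore induces a homeomorphism $|K|/\Gamma\cong|K'/\Gamma|$.
\end{proof}

\section{A lower bound}
\label{sec:lower}

The idea of the lower bound is to enclose the covering complex in a superlevel set
of a quadratic form plus a small multiple of the entropy. The concavity of the
entropy forces all critical points to have small index.

\begin{proposition}
\label{prop:lower}
Let $\widetilde K\to K$ be a regular covering of simplicial complexes with
nontrivial finite deck group. If $\widetilde K$ is $(d-1)$-connected, where
$d\ge1$, then $\widetilde K$ has at least $e^{\sqrt d/8}$ vertices.
\end{proposition}

\begin{proof}
Let $I$ be the vertex set of $\widetilde K$, let $N=|I|$, and choose a subgroup $G$
of the deck group of prime order $p$. Set $B_{uv}=1$ if $u$ and $v$ are equal or
adjacent, and $B_{uv}=0$ otherwise. The function
\[q(x):=\sum_{u,v\in I}B_{uv}x_ux_v\]
on $\Delta^I$ is $G$-invariant, is at most $1$, and equals $1$ on $|\widetilde K|$.
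A vertex of $\widetilde K$ and its neighbors have distinct images in $K$, so
$B_{uv}+B_{u,\gamma v}\le1$ for $1\ne\gamma\in G$. It follows that $q(x)\le1/2$ at
every $G$-fixed point $x$ of $\Delta^I$.

Put $\varepsilon=1/(4\log N)$. For $\delta>0$, define on the relative interior of
$\Delta^I$ the invariant function
\[F(x):=q(x)-\varepsilon\sum_vx_v\log x_v+\delta\sum_v\log x_v.\]
The entropy is at most $\log N$, so $F\le3/4$ at fixed points. If $b$ is the
barycenter of $\Delta^I$, then $q\ge(0.95)^2>0.9$ on the image of the equivariant
map
\[j:|\widetilde K|\to\Delta^I,\qquad j(x)=0.95\,x+0.05\,b.\]
Choose $\delta$ small enough that $F>0.9$ on this image, and choose a regular value
$a\in(3/4,\,0.9)$. Since $F$ tends to $-\infty$ at the boundary of the simplex,
$X:=\{F\ge a\}$ is a compact manifold with boundary. It contains the image of $j$,
and $G$ acts freely on it.

Let $D=\operatorname{diag}(x_v)$ and $C=D^{1/2}BD^{1/2}$. The Hessian of $F$ at $x$
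is the restriction to the tangent space of
\[2B-\varepsilon D^{-1}-\delta D^{-2}
=D^{-1/2}(2C-\varepsilon)D^{-1/2}-\delta D^{-2}.\]
Since $\tr(C^2)=q(x)\le1$, at most $\mu:=4/\varepsilon^2$ eigenvalues of $C$ are
greater than or equal to $\varepsilon/2$. Thus, at every point of $X$, the Hessian
of $-F$ is positive definite on a subspace of codimension at most $\mu$. This
property, read in the affine coordinates, survives a $C^2$-small perturbation. We
can therefore perturb $-F$ in the interior of $X/G$ to a Morse function whose
critical points all have index at most $\mu$. By Morse theory
\cite[Section 3]{Milnor}, $X/G$ is homotopy equivalent to a CW complex of dimension
at most $\mu$.

On the other hand, the classifying map $|\widetilde K|/G\to BG$ has
$(d-1)$-connected homotopy fiber, so it is surjective onto
$H_d(BG;\Z/p)\cong\Z/p$. By means of $j$, it factors up to homotopy through $X/G$.
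Therefore $d\le\mu=64\log^2N$.
\end{proof}

\begin{example}
\label{ex:sharp}
Let $K$ be the join of $n\ge2$ copies of a nontrivial finite group $\Gamma$, viewed
as a discrete set. The action of $\Gamma$ on $|K|$ is free, there are $n$ vertex
orbits, and $K$ is $(n-2)$-connected. Lifting a triangulation of the quotient and
applying Proposition~\ref{prop:lower} gives
\[\nu(|K|/\Gamma)\ge|\Gamma|^{-1}e^{\sqrt{n-1}/8}.\]
Hence the exponent in Theorem~\ref{thm:quotient} has the correct order.
\end{example}

\section{The vertex number of a spherical space form}
\label{sec:forms}

Recall that, for $p\ge2$ and integers $q_1,\dots,q_k$ prime to $p$, the lens space
$L(p;q_1,\dots,q_k)$ is the quotient of $S^{2k-1}\subseteq\C^k$ by the cyclic group
generated by
\[(z_1,\dots,z_k)\mapsto(\zeta^{q_1}z_1,\dots,\zeta^{q_k}z_k),
\qquad\zeta=e^{2\pi i/p}.\]

\begin{theorem}
\label{thm:forms}
For every nontrivial finite group $\Gamma$, there is a constant $C_\Gamma$ such
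that every spherical space form $S^d/\Gamma$ with $d\ge1$ satisfies
\[|\Gamma|^{-1}e^{\sqrt d/8}\;\le\;\nu(S^d/\Gamma)\;\le\; e^{C_\Gamma\sqrt d}.\]
The upper bound is achieved by a PL triangulation, and it also holds for
orthogonal actions that are not free. Every $d$-dimensional lens space
$L(p;q_1,\dots,q_k)$ has a PL triangulation with at most $(6p)^{4\sqrt{d+1}}$
vertices.
\end{theorem}

\begin{proof}
A triangulation of the space form lifts to a triangulation of $S^d$ with $|\Gamma|$
times as many vertices, so the lower bound follows from
Proposition~\ref{prop:lower}.

For the upper bound, consider the finitely many irreducible real representations
$U$ of $\Gamma$. In each, fix an invariant polytope with the origin in its
interior, and let $L_U$ be the barycentric subdivision of its boundary. The action
on $L_U$ is separated. Given an orthogonal action on $\R^{d+1}$, decompose it into
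irreducibles $U_1\oplus\dots\oplus U_k$, and set
\[K:=L_{U_1}*\dots*L_{U_k}.\]
This complex subdivides the boundary of the free sum of the chosen polytopes, so
radial projection identifies it equivariantly with $S^d$. The action on $K$ is
separated, and since $k\le d+1$, it has $O_\Gamma(d)$ vertex orbits.
Theorem~\ref{thm:quotient} now gives the upper bound. Radial projection is a smooth
embedding on each simplex, so when the action is free, $K'/\Gamma$ induces the
standard PL structure on $S^d/\Gamma$.

For a lens space, take instead the join of $k$ regular $2p$-gons, one in each
coordinate line of $\C^k$. The generator rotates the $i$th polygon by $2q_i$ steps.
Each polygon thus has two free orbits of vertices, which alternate around it. The
action is separated, with $\ell=1$ and $n=2k=d+1$, and the last statement follows
from the explicit bound in Theorem~\ref{thm:quotient}.
\end{proof}

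\section{Extension to Stiefel and flag manifolds}
\label{sec:stiefel}

Let $\F$ be $\R$, $\C$, or the quaternions, and fix $k\ge1$. By listing the columns
of a $k\times n$ matrix with orthonormal rows, we write the Stiefel manifold as
\[V_k(\F^n)=\Big\{(x_1,\dots,x_n)\in(\F^k)^n\;\Big|\;\sum_ix_ix_i^*=I\Big\}.\]
Any finite group $\Gamma$ of unitary $k\times k$ matrices over $\F$ acts freely on
it by left multiplication. For $\F=\R$, the group $\{\pm I\}$ gives the projective
Stiefel manifold, and the group of all diagonal sign matrices gives the manifold of
flags $F_1\subset\dots\subset F_k\subset\R^n$.

\begin{theorem}
\label{thm:stiefel}
For fixed $\F$, $k$, and nontrivial $\Gamma$ as above,
\[\nu\big(V_k(\F^n)/\Gamma\big)=\exp\big(\Theta(\sqrt n)\big)
\qquad\text{as }n\to\infty.\]
\end{theorem}

To apply Theorem~\ref{thm:quotient}, we replace the defining equation by a piecewise
linear one, using an approximation that does not depend on $n$. We equip Hermitian
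matrices with the operator norm, and we set $\eta=1/(8k)$ and
\[\varphi(v):=vv^*/|v|,\qquad\varphi(0):=0.\]

Let $L_0$ be the barycentric subdivision of the boundary of an invariant polytope in
$\F^k$ with the origin in its interior. Order its vertex orbits, and let $L$ be the
$r$th edgewise subdivision of $L_0$ with respect to this order \cite{EG}. Then $L$
is invariant, and its simplices are translates of a fixed finite list of simplices
scaled by $1/r$. Let $\varphi'$ be the function that agrees with $\varphi$ at the
vertices of $L$ and is real-linear on the cone over each simplex. It satisfies
$\varphi'(\gamma v)=\gamma\varphi'(v)\gamma^*$, and $\tr\varphi'(v)>0$ for $v\ne0$.
Since $\varphi$ is smooth away from the origin and positively homogeneous of degree
one, the derivative of $\varphi'-\varphi$ on the maximal cones tends uniformly to
zero as $r\to\infty$. Fix $r$ such that $\varphi'-\varphi$ is $\eta$-Lipschitz, and
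define
\[\Phi(z_1,\dots,z_n):=\sum_i\varphi'(z_i).\]

\begin{lemma}
\label{lem:PLmodel}
For every $n\ge k$, the space $\Phi^{-1}(I)$ is $\Gamma$-equivariantly homeomorphic
to $V_k(\F^n)$.
\end{lemma}

\begin{proof}
The substitution $z_i=|y_i|y_i$ identifies $\Phi^{-1}(I)$ with
\[V':=\Big\{y\;\Big|\;\sum_i\big(y_iy_i^*+e(y_i)\big)=I\Big\},
\qquad e(v):=(\varphi'-\varphi)(|v|v).\]
The error term satisfies
\[\|e(v)\|\le\eta|v|^2\quad\text{and}\quad
\|e(v)-e(w)\|\le\eta\,(|v|+|w|)\,|v-w|.\]
For $y\in V'$, let $S=\sum_iy_iy_i^*$. Then $\|S-I\|\le\eta\tr S\le\|S\|/8$, which
gives $\|S-I\|\le1/7$. Thus $V'$ is compact, and $y\mapsto S^{-1/2}y$ is a
continuous equivariant map $V'\to V_k(\F^n)$. It suffices to prove that this map is
bijective.

The preimages of $x\in V_k(\F^n)$ are the points $Ax$, where $A$ is a positive
definite Hermitian matrix satisfying
\begin{equation}
\label{eq:fixed}
A^2=I-E(A),\qquad E(A):=\sum_ie(Ax_i).
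\end{equation}
By the estimate above, any such $A$ has norm at most $2$. On the ball of Hermitian
matrices of norm at most $2$, the identity $\sum_i|x_i|^2=k$ shows that $E$ has norm
at most $4\eta k=1/2$ and is $\frac12$-Lipschitz. The power series of the square
root shows that $T\mapsto(I-T)^{1/2}$ is $1$-Lipschitz for $\|T\|\le1/2$. Hence
$A\mapsto(I-E(A))^{1/2}$ is a contraction of the ball into itself, with positive
definite values. Its unique fixed point is the unique positive definite solution of
\eqref{eq:fixed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiefel}]
The manifold $V_k(\F^n)$ is $(n-k-1)$-connected, so the lower bound follows from
Proposition~\ref{prop:lower}.

For the upper bound, let $K$ be the join of $n$ copies of $L$, realized in
$(\F^k)^n$. It meets every ray from the origin once. The function $\Phi$ is linear
on the cone over each simplex of $K$ and has positive trace on $|K|$. Radial
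projection therefore identifies $\Phi^{-1}(I)$ with the invariant set
\[Z:=\{z\in|K|\;|\;\Phi(z)\in\R I\}.\]
In each simplex, $Z$ is cut out by $c$ linear equations, where $c+1$ is the real
dimension of the space of Hermitian $k\times k$ matrices.

The complex $K$ has $O(n)$ vertices. Although the action on it need not be free,
Theorem~\ref{thm:quotient} gives a subdivision $K'$ such that $K'/\Gamma$ is a
simplicial complex with $N=\exp(O(\sqrt n))$ vertices. Each of its simplices is an
affine copy of a simplex of $K'$, so $Z/\Gamma$ is again cut out by $c$ linear
equations in each simplex. These pieces form a polytopal complex. A vertex of this
complex is determined by its support in $K'/\Gamma$, which has at most $c+1$
elements, so there are at most $N^{c+1}=\exp(O(\sqrt n))$ vertices. A pulling
triangulation adds none, and by Lemma~\ref{lem:PLmodel} it triangulates
$V_k(\F^n)/\Gamma$.
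\end{proof}

\end{document}
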